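# Acceleration in the non-local cane toads equation: a sharp delay of order $t^{5/6}$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider a parabolic equation of Lotka-Volterra type for an invading population whose motility is an unbounded, mutating trait. All individuals at the same place compete, and there is no comparison principle. We prove that the front is located at
$$\alpha^*t^{3/2}-\beta^*t^{5/6}+o(t^{5/6}),$$
and we give a formula for $\beta^*>0$. The logarithmic delay of Fisher-KPP fronts is thus replaced by a power law. The proof uses the Hopf-Cole transform, with the total density as the multiplier of a constraint.

**AMS Class. No:** 35B25, 35B40, 35K57, 49L25, 92D15

## 1 Introduction

During an invasion, the most mobile individuals reach the edge of the range first and reproduce there, so the front accelerates. The standard model of this effect was proposed in [2]. The density $n(t,x,\theta)$ of individuals with position $x\in\mathbb R$ and motility $\theta>1$ solves
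$$\partial_tn=\theta\,\partial_x^2n+\partial_\theta^2n+n(1-\rho),\qquad \partial_\theta n(t,x,1)=0,\tag{1.1}$$
$$\rho(t,x)=\int_1^\infty n(t,x,\theta)\,d\theta.\tag{1.2}$$
We allow both localized and front-like initial data:
$$0\le n^0\le C_0\,\mathbf 1_{\{x\le C_0,\ \theta\le C_0\}},\qquad n^0\not\equiv0.\tag{1.3}$$

For the Fisher-KPP equation, saturation delays the front by a logarithmic term [7]. The same holds for (1.1) when the motility is bounded [6]. Our purpose is to find the delay when the motility is unbounded.

We start from the method of Barles, Mirrahimi and Perthame [1], which goes back to [11]. One studies $\epsilon\ln n$ instead of $n$. The non-local term then acts as the multiplier of a constraint on the maximum, and the population concentrates where this maximum is reached. For a large time $T$, set
$$\epsilon=1/T,\qquad (s,\xi,\eta)=(t/T,\ x/T^{3/2},\ \theta/T),\qquad u_\epsilon=\epsilon\ln n .$$
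Then
$$\partial_su_\epsilon=\epsilon\eta\,\partial_\xi^2u_\epsilon+\epsilon\,\partial_\eta^2u_\epsilon+\eta|\partial_\xi u_\epsilon|^2+|\partial_\eta u_\epsilon|^2+1-\rho.\tag{1.4}$$
Formally, there is now one constraint $\max_\eta u\le0$ at each position. We expect $\rho=0$ where it is strict and $\rho=1$ where it is saturated.

The action associated with (1.4) is
$$\mathcal C(\xi,\eta)=\int_0^1\Big(\frac{\xi'^2}{4\eta}+\frac{\eta'^2}4\Big)ds,$$
for absolutely continuous paths starting at $(0,0)$ with $\eta\ge0$. It is multiplied by $\lambda^2$ under $(\xi,\eta)\mapsto(\lambda^{3/2}\xi,\lambda\eta)$. Hence there is a unique $\alpha^*>0$ such that
$$\min\big\{\mathcal C(\xi,\eta):\ \xi(s)\ge\alpha^*s^{3/2}\text{ on }[0,1]\big\}=1.\tag{1.5}$$
Let $(\xi_*,\eta_*)$ be the minimizer, and put $p=\xi_*'/(2\eta_*)$, $p_1=p(1)$ and $\eta_1=\eta_*(1)$. Let $-\omega_1\approx-2.338$ be the largest zero of the Airy function. We define
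$$A=\omega_1\int_0^1\eta_*^{1/3}|p'|^{2/3}ds,\qquad \kappa=\frac1{p_1}\int_0^1s^{5/6}|p'|\,ds,\qquad \beta^*=\frac{A}{p_1(1+\kappa)}.\tag{1.6}$$
These numbers are finite and positive by Theorem 2.1 below.

**Theorem 1.1.** *Assume (1.3). For every $\delta>0$, as $t\to\infty$,*
$$\sup\big\{\rho(t,x):\ x\ge\alpha^*t^{3/2}-(\beta^*-\delta)t^{5/6}\big\}\to0,$$
$$\sup\big\{|\rho(t,x)-1|:\ \delta t^{3/2}\le x\le\alpha^*t^{3/2}-(\beta^*+\delta)t^{5/6}\big\}\to0.$$
*In particular, for every level $m\in(0,1)$,*
$$\max\{x:\rho(t,x)\ge m\}=\alpha^*t^{3/2}-\beta^*t^{5/6}+o(t^{5/6}).$$

**Theorem 1.2.** *Assume (1.3). Let $x_t/t^{3/2}\to\alpha^*$, with $x_t\le\alpha^*t^{3/2}-(\beta^*+\delta)t^{5/6}$ for some $\delta>0$. Then $t\,n(t,x_t,t\eta)\,d\eta$ converges weakly to the Dirac mass at $\eta_1$. Moreover $\frac32\alpha^*>2\sqrt{\eta_1}$, so the front is strictly faster than the Fisher-KPP speed of the trait it carries.*

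The rate $t^{3/2}$ was predicted in [4]. It was proved, with prefactor $4/3$, for local competition in [3, 5]. For (1.1)-(1.2), weak bounds were obtained in [5]. The closest work is that of Calvez, Henderson, Mirrahimi, Turanova and Dumont [8]. They discovered the constant $\alpha^*\approx1.315$, through a penalized action whose minimizers obey the constraint in (1.5). For front-like data they proved
$$\liminf_{t\to\infty}t^{-3/2}\min\{x:\rho\le1/2\}\ \le\ \alpha^*\ \le\ \sup_{m>0}\ \limsup_{t\to\infty}t^{-3/2}\max\{x:\rho\ge m\}.$$
They give no correction term, which is the object of this paper. Since we need the leading term for all large times, we derive it along the way.

Formula (1.6) has a simple interpretation. The ancestors of the individuals at the front travelled for a long time along the front itself. Keeping clear of the saturated region costs them a factor $e^{-At^{1/3}}$. A delay $\beta t^{5/6}$ gains $p_1\beta t^{1/3}$ in the exponent at the end of their path. It gains a further $\kappa p_1\beta t^{1/3}$ because the front was also delayed in the past. The cost and the gains balance at $\beta=\beta^*$.

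Related Airy corrections occur for Fisher-KPP equations with a prescribed time-dependent diffusivity [13, 16, 19]. Here the obstacle is created by the solution, and the feedback must be shown to be stable. This comes from the inequality $\kappa<1$, used in the spirit of the uniqueness proof in [9]. The Hamilton-Jacobi approach to fronts is that of [12]. We also borrow exponential weights from Davies [10], averages of $\ln n$ from Nash [18], the evolution of $|\partial_xn|^2/n$ from Hamilton [14], and the relative entropy of Lotka-Volterra systems (see [15]).

We do not study the profile of the front, nor the region $x=o(t^{3/2})$.

Section 2 collects the properties of the optimal path and two general inequalities for $u_\epsilon$. Section 3 shows that $\rho$ relaxes to $1$ where the population is established. Section 4 bounds $u_\epsilon$ with precision $o(\epsilon^{2/3})$. The theorems are proved in Section 5.

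## 2 Preliminary results

A shift of time by one moves the curves of Theorem 1.1 by $O(\sqrt t)$. We therefore take the initial time to be $t=1$, that is, $s=\epsilon$. The usual fixed point argument gives a unique global solution in the class of functions that are $O(e^{-\theta})$ locally uniformly in time. It is smooth and positive for $t>1$.

The letters $C,c$ denote positive constants independent of $T$. We write
$$\mathcal L=\theta\partial_x^2+\partial_\theta^2,\qquad H[\Phi]=\partial_s\Phi+\eta|\partial_\xi\Phi|^2+|\partial_\eta\Phi|^2+1 .$$

**Theorem 2.1.** *Problem (1.5) has a unique minimizer. With $q(s)=\int_s^1p^2$, the following holds.*

*(a) On $(0,1]$, $p$ is positive, nonincreasing, nonconstant and locally Lipschitz, and $\eta_*'=2q$. Moreover*
$$|p'|\le\frac p{2s},\quad p\le\frac{p_1}{\sqrt s},\quad q\le C\ln\frac es,\quad \eta_1s\le\eta_*\le Cs\ln\frac es,\quad \xi_*\le Cs^{3/2}\ln\frac es .$$

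*(b) We have $\xi_*(1)=\alpha^*$, and $p=p_1$ on $[\tau,1]$ for some $\tau\in(0,1)$. For a.e. $s$ with $p'(s)\ne0$, we have $\xi_*(s)=\alpha^*s^{3/2}$.*

*(c) We have $(4/(3\alpha^*))^{4/3}\le1.03$ and $\kappa<1$, and*
$$\tfrac32\alpha^*p_1=1+\eta_1p_1^2<2.\tag{2.1}$$

*(d) There are $\nu\in(0,1/8]$ and $\delta_0\in(0,1)$ such that the functions*
$$\Phi_0=\frac{\eta^2}{4s}-s,\qquad \Phi_1=\int_0^s(\eta_*p^2+q^2)-s+p\,(\xi-\xi_*)+q\,(\eta-\eta_*)+\frac\nu s(\eta-\eta_*)^2$$
*satisfy $\Phi_0-\Phi_1\ge cs^{3/2}$ whenever $s\le\tau$ and $\xi\le\delta_0s^{3/2}$.*

The proof is in Appendix A. Using $\xi_*'=2\eta_*p$, $\eta_*'=2q$ and $q'=-p^2$, we compute
$$H[\Phi_0]=0,\qquad H[\Phi_1]=|p'|(\xi_*-\xi)-\nu(1-4\nu)\frac{(\eta-\eta_*)^2}{s^2}.\tag{2.2}$$

**Lemma 2.2.** *Let $n\ge0$ satisfy (1.2), (1.3), the Neumann condition and $\partial_tn\le\mathcal Ln+n(1-\rho)$. Then*
$$n\le Ce^{2t-\theta},\qquad \int_{|x'-x|\le\sqrt T}\rho(t,x')\,dx'\le C\sqrt T\quad(1\le t\le T).\tag{2.3}$$

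*Proof.* The function $Ce^{2t-\theta}$ is a supersolution, which gives the first bound. Hence $\int\theta n\,d\theta\le3T\rho+C$ for $t\le T$. Let $M(t)$ be the average of $\rho$ with weight $\operatorname{sech}((x'-x)/\sqrt T)$. Since $|\operatorname{sech}''|\le\operatorname{sech}$, Jensen's inequality gives $M'\le4M+C-M^2$. So $M$ is bounded. ∎

We use two standard facts. First, scale $x$ by $\sqrt\theta$ and reflect at $\theta=1$. The local maximum principle [17] then gives, for $t\ge2$ and any nonnegative subsolution of $\partial_tn=\mathcal Ln+n$,
$$n(t,x,\theta)\le\frac C{\sqrt\theta}\sup_{t-1\le t'\le t}\iint_{|x'-x|\le\sqrt\theta,\ |\theta'-\theta|\le1}n(t',x',\theta').\tag{2.4}$$
With (2.3), this yields $n\le C\sqrt t$.

Second, let $(X,\Theta)$ be the diffusion generated by $\mathcal L$, started at $(x,\theta)$. Then $\Theta$ is a reflected Brownian motion, and $X$ is Gaussian given $\Theta$. Hence
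$$\mathbb P\Big(\sup_{[0,t]}|\Theta-\theta|\ge r\ \text{ or }\ |X_t-x|\ge r'\Big)\le4e^{-r^2/(4t)}+2e^{-r'^2/(4(\theta+r)t)}.\tag{2.5}$$

**Lemma 2.3.** *Let $\Phi$ be locally Lipschitz on $(0,1]\times\mathbb R\times[0,\infty)$, with derivatives of polynomial growth in $(\xi,\eta)$. Assume $\Phi(\epsilon,\xi,\eta)\le C\epsilon\ln^2\epsilon$ for $\xi\le C_0\epsilon^{3/2}$, $\eta\le C_0\epsilon$. Suppose that for each $\epsilon$ there are bounded functions $W(s,\xi,\eta)$ and $E(s)\ge-1$, with $E=0$ in a fixed neighborhood of $s=1$, such that almost everywhere*
$$H[\Phi]-\rho\le W,\qquad \int(Wh^2-\epsilon^2\eta h'^2)\,d\xi\le E(s)\int h^2d\xi\quad\text{for all }h\in H^1(\mathbb R).$$
*Then, for $\xi\ge0$ and $\epsilon\le\eta\le4$,*
$$u_\epsilon(1,\xi,\eta)\le-\Phi(1,\xi,\eta)+\int_\epsilon^1E\,ds+C\epsilon\ln^2\epsilon .$$
*This is uniform on sets near which $\Phi$ is bounded and Lipschitz.*

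*Proof.* Let $\tilde n$ solve (1.1) with the same $\rho$ and with initial datum $n^0\mathbf 1_{\{x>-T^2\}}$. Apply (2.5) with $r=T^{5/4}$ and $r'=T^2$. It shows that $n-\tilde n=O(e^{-KT})$ for every $K$ at the points considered.

Put $h=\tilde ne^{\Phi/\epsilon}$. Integration by parts gives
$$\frac\epsilon2\frac d{ds}\iint h^2=\iint(H[\Phi]-\rho)h^2-\epsilon^2\iint(\eta h_\xi^2+h_\eta^2)\le E\iint h^2 .$$
To justify this, first replace $\Phi$ by $\min(\Phi,\,k-(1+\|W\|_\infty)s)$, which satisfies the same inequality. Then let $k\to\infty$. We obtain $\epsilon\ln\|h(s)\|_{L^2}\le\int_\epsilon^sE+C\epsilon\ln^2\epsilon$.

Finally, $\Phi/\epsilon$ varies by $O(1)$ on the box in (2.4). The conclusion follows from (2.4) and the Cauchy-Schwarz inequality. ∎

For lower bounds, take smooth compactly supported functions $\chi,\tilde\chi$ of unit $L^2$ norm. We denote by $\langle\cdot\rangle$ the average over $(a,b)$ with density $\chi(a)^2\tilde\chi(b)^2$.

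**Lemma 2.4.** *Consider the paths $\xi(s)=\xi^0(s)+a\ell(s)$ and $\eta(s)=\eta^0(s)+bk(s)>\epsilon$, where $\xi^0,\eta^0$ and $\ell,k>0$ are Lipschitz. Along these paths,*
$$\frac d{ds}\Big(\langle u_\epsilon\rangle+\frac\epsilon2\ln(\ell k)\Big)\ge\Big\langle1-\rho-\frac{\xi'^2}{4\eta}-\frac{\eta'^2}4-\frac{\epsilon^2\eta\|\chi'\|_2^2}{\ell^2}-\frac{\epsilon^2\|\tilde\chi'\|_2^2}{k^2}\Big\rangle.$$

*Proof.* Let $\varphi$ be the density of $(\xi(s),\eta(s))$, and let $(v_1,v_2)$ be the velocity field. By (1.4),
$$\frac d{ds}\iint\varphi u_\epsilon=\iint\varphi\big(1-\rho+\eta|\partial_\xi u_\epsilon|^2+|\partial_\eta u_\epsilon|^2\big)+(\varphi v_1-\epsilon\eta\varphi_\xi)\partial_\xi u_\epsilon+(\varphi v_2-\epsilon\varphi_\eta)\partial_\eta u_\epsilon.$$
Minimize the integrand over $\nabla u_\epsilon$ and expand the squares. The cross terms give $-\frac\epsilon2\iint\varphi\operatorname{div}v=-\frac\epsilon2(\ell'/\ell+k'/k)$. The other terms are those stated. ∎

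The next lemma is the linear bound of [4, 5].

**Lemma 2.5.** *We have $\alpha^*\le4/3$. For $\alpha>4/3$ and $t$ large, $\rho\le e^{-ct}$ on $\{x\ge\alpha t^{3/2}\}$. For $t$ large,*
$$n(t,x,\theta)\le e^{-ct}\quad\text{if }x\ge1.24\,t^{3/2}\text{ and }\theta\notin[t/2,3t/2].\tag{2.6}$$

*Proof.* Let $\psi=(\eta+Z^2)^2/(4s)$, where $Z\ge0$ solves $Z^3+3\eta Z=3\xi_+$. Then $\psi_\xi=Z/s$ and $\psi_\eta=(\eta-Z^2)/(2s)$, so $H[\psi-s]=0$.

The inequality $\psi(1,\xi,\eta)\le1$ means that $\eta\le2$ and $\xi\le\frac23(1+\eta)\sqrt{2-\eta}$. The last expression is at most $4/3$. It is below $1.23$ when $\eta\notin(1/2,3/2)$.

Along any path, $\psi$ increases by at most the action. Applying this to $\psi(s+\gamma,\cdot)$ and letting $\gamma\to0$ gives $\psi(1,\alpha^*,\eta_1)\le1$. Thus $\alpha^*\le4/3$.

For the other claims, use Lemma 2.3 with $\Phi=\psi(s,\min(\xi,2),\eta)-s$ and $W=E=0$. For $\theta\ge4t$, use (2.3). ∎

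## 3 Regularity results for $\rho$

We need slightly more general growth rates. Let $R$ be smooth, with $-1\le R'\le-c<0$, and with $R(\rho)=1-\rho$ for $\rho\ge1-\mu$, where $\mu\in(0,1]$. Then $-\rho\le R(\rho)\le1-\rho$.

Fix $\Lambda\ge1$ and let $T\to\infty$. Let $n$, which may depend on $T$, satisfy the hypotheses of Lemma 2.2. Consider a sequence $(t_T,x_T)$ with $T/2\le t_T\le\Lambda T$, and set
$$\sigma=t-t_T,\qquad y=(x-x_T)/\sqrt T,\qquad B_K=\{-K\le\sigma\le0,\ |y|\le K\}.$$
We call the sequence *regular* if there is $c>0$ such that, for every $K$ and for $T$ large, the following holds on $B_K$:

- $n$ is a positive solution of $\partial_tn=\mathcal Ln+nR(\rho)$;
- $n\le e^{-cT}$ for $\theta\notin[2T/5,9T/5]$.

**Theorem 3.1.** *Let $(t_T,x_T)$ be regular.*

*(i) For every $K$ and for $T$ large, we have on $B_K$*
$$\rho\le C,\qquad|\rho(\sigma,y)-\rho(\sigma,y')|\le C|y-y'|^{1/2}+o(1).$$
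*The constant $C$ depends neither on $K$ nor on the sequence.*

*(ii) Suppose there are $L_0,m>0$ such that, for every $K$ and for $T$ large, $\int_{y-L_0}^{y+L_0}\rho(\sigma,y')dy'\ge m$ on $B_K$. Then $\rho(t_T,x_T)\to1$.*

We first derive a dissipation inequality and localize it. We then use the theorem to study growth along a segment and saturation behind the front.

### 3.1 A dissipation inequality

Let $N=Tn$, as a function of $(\sigma,y,\eta)$. Then $\rho=\int N\,d\eta$ and $N_\sigma=\eta N_{yy}+\epsilon^2N_{\eta\eta}+RN$. With $z=\ln N$ and $j=Nz_y^2$, differentiation gives
$$j_\sigma-\eta j_{yy}-\epsilon^2j_{\eta\eta}=-2\eta Nz_{yy}^2-2\epsilon^2Nz_{y\eta}^2+Rj+2R_yN_y.\tag{3.1}$$
Here $R_y=R'(\rho)\rho_y$.

Let $I=[1/3,2]$ and $\mathcal R=\int_{\eta\notin I}j\,d\eta$. We claim that
$$\iint_{B_K}\mathcal R\to0\quad\text{for every }K.\tag{3.2}$$
By regularity and (2.3), $N\le e^{-c(1+\eta)T}$ for $\eta\notin[2/5,9/5]$. There, $v=\sqrt N\le1$ satisfies
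$$v_\sigma-\eta v_{yy}-\epsilon^2v_{\eta\eta}+\rho v\ge\eta v_y^2/v\ge\epsilon j/4.$$
Integrate against a cut-off in $y$ times a cut-off in $\eta$ that vanishes on $[2/5,9/5]$ and equals $1$ outside $I$. After integration by parts and use of (2.3), the left side is exponentially small. This proves (3.2).

Choose $w\in C_c^\infty(1/4,3)$ with $0\le w\le7\eta$ and $w=\frac52-\eta$ on $I$. Define
$$J=\int wj\,d\eta,\qquad P=\int wN\,d\eta,\qquad Q=\int\eta N\,d\eta,\qquad F=J-\int_1^\rho R(r)\,dr .$$
The quantity $F$ is comparable to $J+R^2$, and $|R|$ is comparable to $|1-\rho|$. Combine (3.1) with $j=N_{yy}-Nz_{yy}$ and $\rho_\sigma=Q_{yy}+\rho R$. Since $w''=0$ on $I$, we get
$$F_\sigma\le\Big(\int w\eta j\Big)_{yy}+\big(R(P-Q)_y\big)_y+R_y(P+Q)_y-\int N\big(2w\eta z_{yy}^2+Rwz_{yy}+R^2\big)+C\mathcal R .$$

The weight $w$ was chosen so that $P+Q=\frac52\rho+S$, where $S$ involves only traits outside $I$. By Cauchy-Schwarz, $S_y^2\le C\mathcal R$. Hence $R_y(P+Q)_y\le-c\rho_y^2+C\mathcal R$. Also, $w\le7\eta$ gives
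$$|Rwz_{yy}|\le\tfrac{15}{16}R^2+\tfrac{28}{15}w\eta z_{yy}^2 .$$
Setting $\mathcal D=\int wNz_{yy}^2\,d\eta+\rho R^2+\rho_y^2$, we obtain
$$F_\sigma+c\mathcal D\le\Big(\int w\eta j\Big)_{yy}+\big(R(P-Q)_y\big)_y+C\mathcal R.\tag{3.3}$$

### 3.2 Local bounds and relaxation

Let $0\le\zeta_0\le1$ be smooth, supported in $(-2,2)^2$ and equal to $1$ on $[-1,1]^2$. For $L\ge1$, put $\zeta=\zeta_0(\sigma/L^2,y/L)$. Multiply (3.3) by $\zeta^6$ and integrate over $\sigma\le0$. We have $(P-Q)_y=2P_y-\frac52\rho_y-S_y$ and $P_y^2\le C\rho J$. Young's inequality and (3.2) give, for fixed $L$,
$$\int\zeta^6F\Big|_{\sigma=0}+c\iint\zeta^6\mathcal D\le\frac C{L^2}\iint\zeta^4(J+R^2)+o(1).$$
Next, $J=P_{yy}-\int wNz_{yy}\le P_{yy}+C\sqrt{\rho\mathcal D}$. By (2.3), the integral of $\rho$ over the support of $\zeta$ is $O(L^3)$. Thus, for any $\gamma>0$,
$$L^{-2}\iint\zeta^4J\le\gamma\iint\zeta^6\mathcal D+C_\gamma/L.$$
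It follows that
$$\int\zeta^6F\Big|_{\sigma=0}+c\iint\zeta^6\mathcal D\le\frac C{L^2}\iint\zeta^4R^2+\frac CL+o(1).\tag{3.4}$$

*Proof of (i).* Take $L=1$. Since $\zeta^4R^2\le C+C(\zeta^6\rho R^2)^{2/3}$, (3.4) gives $\int_{-1}^1F(0,y)\,dy\le C$. As $w\ge1/2$ on $I$, the function $(\int_IN\,d\eta)^{1/2}$ is bounded in $H^1(-1,1)$ at $\sigma=0$. Its square differs from $\rho$ by $o(1)$, uniformly. Any sequence of points of $B_K$ is again regular, and (i) follows.

*Proof of (ii).* The lower bound on the mass gives the Poincaré inequality $\int g^2\le C\int(\rho g^2+g_y^2)$ for $g$ supported in $[-2L,2L]$. Its constant is independent of $L$. With $g=\zeta^3R$, we get
$$\iint\zeta^6R^2\le C\iint\zeta^6\mathcal D+CL^{-2}\iint\zeta^4R^2.$$
Moreover $L^{-2}\zeta^4\le\gamma\zeta^6+C_\gamma L^{-6}$, and $R$ is bounded by (i). So the first term on the right of (3.4) can be absorbed, up to $O(L^{-3})$. Hence $\limsup\int_{-1}^1F(0,y)\,dy\le C/L$ for every $L$. Together with (i), this gives $\rho(t_T,x_T)\to1$. ∎

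### 3.3 Growth along a segment

**Lemma 3.2.** *Consider segments $x(t)=x_0+v\sqrt T(t-t_0)$, $t\in[t_0,t_1]$, where $v$ is fixed. Assume that every sequence of points on them is regular, and that*
$$\int_0^1\rho(t_0,x_0+y\sqrt T)\,dy\ge e^{-h_T}.$$
*Assume also one of the following.*

*(a) $v=0$ and $h_T\le KT$. In this case set $r=R(0)$.*

*(b) $h_T=o(T)$ and $r:=R(0)-v^2/(4\eta_1)>0$. For each $\gamma'>0$, $n$ is exponentially small in $T$ when $|\theta/T-\eta_1|\ge\gamma'$, at distance $O(\sqrt T)$ from the segment.*

*Then for each $\gamma\in(0,r)$ there are $L,m>0$, independent of the segments, such that for $T$ large and $t\in[t_0,t_1]$,*
$$\int_{-L}^L\rho(t,x(t)+y\sqrt T)\,dy\ge\min\big(m,\ e^{(r-\gamma)(t-t_0)-h_T-1}\big).$$

*Proof.* Let $\varphi(y)=\cos^k(\pi y/2L)$ on $[-L,L]$, with $k\ge3$. Let $M(t)=\int\varphi\,\rho(t,x(t)+y\sqrt T)\,dy$. Then
$$M'=\iint(\eta\varphi''-v\varphi')N+\int\varphi\rho R(\rho),\qquad \eta\varphi''-v\varphi'\ge-\Big(\frac k{k-1}\frac{v^2}{4\eta}+\frac{\pi^2k\eta}{4L^2}\Big)\varphi.$$
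In case (a), discard the traits $\eta>K+2\Lambda+1$, using (2.3). In case (b), discard the traits with $|\eta-\eta_1|\ge\gamma'$. The error is $o(e^{-h_T})$ in both cases. Choose $\gamma'$ small, then $k$ large, then $L$ large. Since $R(\rho)\ge R(0)-\rho$, we get $M(t_0)\ge e^{-h_T-1}$ and
$$M'\ge\Big(r-\frac\gamma3-\sup_{|y|\le L}\rho\Big)M-o(e^{-h_T}).$$
By Theorem 3.1(i), there is $m>0$ such that $M\le m$ implies $\sup_{|y|\le L}\rho\le\gamma/3$. Thus $M'\ge(r-\gamma)M$ whenever $e^{-h_T-1}\le M\le m$, and $M'>0$ when $M=m$. The lemma follows. ∎

### 3.4 Saturation behind the front

**Theorem 3.3.** *Let $n$ solve (1.1)-(1.3). Assume that $\rho\to1$ uniformly on $\frac54t^{3/2}\le x\le\alpha t^{3/2}$, for some $\alpha>5/4$. Then $\rho\to1$ uniformly on $\delta t^{3/2}\le x\le\alpha t^{3/2}$, for every $\delta>0$.*

*Proof.* Put $d=(\alpha-5/4)/8$. Let $t_1\to\infty$ and $\delta t_1^{3/2}\le x_1\le\frac54t_1^{3/2}$. Define $T$ by $x_1=(\frac54+4d)T^{3/2}$. Then $T\le t_1\le\Lambda T$, where $\Lambda$ depends only on $\delta$ and $\alpha$.

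For a small $\mu$, choose $R$ as above with $R\le2\mu$. Let $\bar n=n$ for $t\le T$, and let $\bar n$ solve $\partial_t\bar n=\mathcal L\bar n+\bar nR(\bar\rho)$ afterwards, with $\bar\rho=\int\bar n\,d\theta$. We show that $\bar n$ stays saturated and that $n$ stays close to it.

**Step 1 (Traits of $\bar n$).** For $T\le t\le\Lambda T$ we have $\bar n\le e^{2\mu\Lambda T}\,\mathbb E\,n(T,X_{t-T},\Theta_{t-T})$. Use (2.6), the bound $n(T)\le C\sqrt T$, and (2.5) with $r=T/20$ and $r'=dT^{3/2}$. For $\theta\ge(2\Lambda+1)T$, use (2.3) instead. If $\mu$ is small, we obtain
$$\bar n\le e^{-cT}\quad\text{for }|x-x_1|\le3dT^{3/2},\ \theta\notin[0.45\,T,\,1.7\,T].\tag{3.5}$$

**Step 2 (Saturation of $\bar n$).** In this range of $x$ and for $0\le T-t=O(1)$, we have $\rho\to1$, so $R(\rho)=1-\rho$. Every sequence in
$$\Omega=\{T\le t\le\Lambda T,\ |x-x_1|\le2dT^{3/2}\}$$
is therefore regular for $\bar n$. Lemma 3.2(a), with $t_0=T$ and $h_T=1$, bounds the local mass from below. By Theorem 3.1(ii), $\bar\rho\to1$ uniformly on $\Omega$.

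**Step 3 (Relative entropy).** Let $G=n-\bar n-\bar n\ln(n/\bar n)$, so that $G\ge(\sqrt n-\sqrt{\bar n})^2$. This function of $(n,\bar n)$ is convex and homogeneous of degree one. Hence
$$\partial_tG\le\mathcal LG+R(\bar\rho)G+(1-\rho-R(\bar\rho))(n-\bar n).$$
The integral in $\theta$ of the last term is at most $\frac14(1-\bar\rho-R(\bar\rho))^2$. This is at most $1$ everywhere, and it vanishes on $\Omega$ for $T$ large.

By (2.3) and the maximum principle, $|\ln(n/\bar n)|\le Ce^{2\Lambda T}$. So $\int_{\theta>KT}\theta G\,d\theta\le Ce^{-T}$ with $K=4\Lambda+2$. Let $y=(x-x_1)/\sqrt T$ and $\mathcal E=\iint G\operatorname{sech}(\gamma y)\,d\theta\,dy$. Then
$$\mathcal E'\le(2\mu+K\gamma^2)\mathcal E+C_\gamma\big(e^{-2\gamma dT}+e^{-T}\big),\qquad\mathcal E(T)=0.$$
Choose $\gamma$ with $\gamma d\le1/2$ and $\Lambda K\gamma\le d/2$. Take $\mu$ small enough that also $2\mu\Lambda\le\gamma d/2$. Then $\mathcal E\le CTe^{-\gamma dT}$ up to time $\Lambda T$.

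**Step 4 (Conclusion).** We have $n\le2G+2\bar n$. By (3.5) and (2.4), the sequence $(t_1,x_1)$ is regular for $n$. At time $t_1$ we also have $\int_{-1}^1(\sqrt\rho-\sqrt{\bar\rho})^2dy\le C\mathcal E\to0$. Step 2 and Theorem 3.1(i) give $\rho(t_1,x_1)\to1$. ∎

## 4 Sharp bounds on $u_\epsilon$

From now on $n$ solves (1.1)-(1.3). In this section $T_0$ is fixed and $T=1/\epsilon\to\infty$.

**Theorem 4.1.** *Let $d=d_\epsilon\ge0$ be continuous on $[0,1]$. Assume that $\rho\ge9/10$ for $T_0\epsilon\le s\le1$ and $\delta_0s^{3/2}\le\xi\le\alpha^*s^{3/2}-d(s)$. Then, uniformly for $0\le\xi\le2$ and $\epsilon\le\eta\le4$,*
$$u_\epsilon(1,\xi,\eta)\le-p_1(\xi-\alpha^*)-\nu(\eta-\eta_1)^2+\int_0^1|p'|\,d\;ds-A\epsilon^{2/3}+o(\epsilon^{2/3}).$$

**Theorem 4.2.** *Let $\alpha\ge\alpha^*$ be fixed, and let $\beta=\beta_T\le\beta^*$ satisfy $|\beta|=o(T^{2/3})$. Assume that $\rho(t,x)\le1/t$ for $T_0\le t\le T$ and $x\ge\alpha t^{3/2}-\beta t^{5/6}$. Set*
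$$M_T=\int_0^1\rho\big(T,\alpha T^{3/2}-\beta T^{5/6}+y\sqrt T\big)dy.$$

*(i) If $\beta=0$, then $\ln M_T\ge\big(1-(\alpha/\alpha^*)^{4/3}\big)T-o(T)$.*

*(ii) If $\alpha=\alpha^*$, then $\ln M_T\ge-\big(p_1(1+\kappa)(\beta^*-\beta)+o(1+|\beta|)\big)T^{1/3}$.*

Both proofs rest on the Rayleigh formula for the Airy operator. For $\eta,f>0$,
$$\inf\Big\{\int_0^\infty(\eta\chi'^2+fa\chi^2)\,da:\ \chi\in C_c^\infty(0,\infty),\ \|\chi\|_2=1\Big\}=\omega_1\eta^{1/3}f^{2/3}.\tag{4.1}$$

### 4.1 The upper bound

Fix a small $s_0>0$. By Theorem 2.1(d), we can choose $c_0\in(0,1/5)$ so that in
$$\Phi=\max\big(\Phi_1,\ \Phi_0-c_0(s-s_0)_+\big)$$
the second function is the larger one whenever $s\le\tau$ and $\xi\le\delta_0s^{3/2}$. The condition of Lemma 2.3 at $s=\epsilon$ follows from Theorem 2.1(a). We now choose $W$ and $E$ for a.e. $s$.

If $p'(s)=0$, then $H[\Phi]\le0$ by (2.2), and we take $W=E=0$. This includes all $s>\tau$.

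If $p'(s)\neq0$, then $\xi_*(s)=\alpha^*s^{3/2}$. Where $\Phi=\Phi_1$ we have $\xi>\delta_0s^{3/2}$, and therefore
$$H[\Phi_1]\le|p'|\,\alpha^*s^{3/2}\le\alpha^*p_1/2\le2/3.\tag{4.2}$$
For $s<T_0\epsilon$ we take $W=E=2/3$, which contributes $O(\epsilon)$.

For $s\ge T_0\epsilon$, let $z=\xi-\alpha^*s^{3/2}+d(s)$. Where $\Phi=\Phi_1$ and $z<0$, the hypothesis and (4.2) give $H[\Phi]-\rho\le-1/5$. By (2.2), we may take $W=E=|p'|d$ for $s\le s_0$. For $s>s_0$ we may take $W=|p'|d-V$, where
$$V=\min\Big(c_0,\ |p'|z+\frac\nu2(\eta-\eta_*)^2\Big)\ \text{ if }z\ge0,\qquad V=c_0\ \text{ if }z<0.$$
In this last case, let $e_\epsilon(s)\in[0,c_0]$ be the infimum over $\eta$ of the bottom of the spectrum of $-\epsilon^2\eta\partial_z^2+V$. We take $E=|p'|d-e_\epsilon$, and we claim that
$$\liminf_{\epsilon\to0}\epsilon^{-2/3}e_\epsilon(s)\ge\omega_1\eta_*^{1/3}|p'|^{2/3}.$$

If $|\eta-\eta_*|\ge\epsilon^{1/4}$, then $V\ge c\epsilon^{1/2}\gg\epsilon^{2/3}$. Otherwise set $z=\epsilon^{2/3}a$ and $K=c_0\epsilon^{-2/3}$. The operator dominates $\epsilon^{2/3}(-\eta\partial_a^2+V_K)$, where $V_K=\min(K,|p'|a)$ for $a\ge0$ and $V_K=K$ for $a<0$. As $K\to\infty$, normalized functions of bounded energy are bounded in $H^1$ and tight in $L^2$. Their limits vanish on $\{a<0\}$. Lower semicontinuity and (4.1) prove the claim.

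Apply Lemma 2.3 and Fatou's lemma, and then let $s_0\to0$. Since
$$\Phi(1,\xi,\eta)\ge\Phi_1(1,\xi,\eta)=p_1(\xi-\alpha^*)+\nu(\eta-\eta_1)^2,$$
Theorem 4.1 follows. ∎

### 4.2 The lower bound

Fix $\gamma>0$. We choose $\chi\in C_c^\infty(0,\infty)$ and a positive, locally Lipschitz function $l$ on $(0,1]$, equal to $s^{5/6}$ near $0$, such that
$$\int_0^1\Big(\frac{\eta_*\|\chi'\|_2^2}{l^2}+\langle a\rangle|p'|\,l\Big)ds\le A+\gamma.\tag{4.3}$$
To do so, take $\chi$ nearly optimal in (4.1) for $\eta=f=1$. Away from $0$, let $l$ approximate $(\eta_*/(|p'|+\gamma'))^{1/3}$, with $\gamma'$ small. Near $0$, the choice $l=s^{5/6}$ gives an integrand $O(s^{-2/3}\ln(e/s))$, which is integrable.

Let $\tilde\chi$ be even and supported in $(-1,1)$. Put $\lambda=(\alpha/\alpha^*)^{2/3}$ and $c_\chi=1/\max\operatorname{supp}\chi$. On $[T_0\epsilon,1]$ we apply Lemma 2.4 to the paths
$$\xi=\lambda^{3/2}\xi_*+g+a\ell,\qquad \eta=\lambda\eta_*+b\sqrt{\epsilon s},$$
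where
$$g=\min\big(-\beta\epsilon^{2/3}s^{5/6},\ s^{3/2}\big),\qquad \ell=\min\Big(\epsilon^{2/3}l,\ c_\chi\sqrt{\epsilon^2+\epsilon(1-s)}\Big).$$
We enlarge $T_0$ so that $\eta\ge\eta_*/2>\epsilon$. By the hypothesis and Lemma 2.5, we may also assume $\rho\le1/t=\epsilon/s$ along all these paths.

*The starting value.* At $t=T_0$, in the original variables, the distribution of the paths has a shape independent of $T$. It lies at distance $O(\ln T)$ from the origin. Translate it there from a fixed position during $2\le t\le T_0$, and apply Lemma 2.4 with $\epsilon=1$. Since $\rho$ is bounded on this time interval and $n(2,\cdot)>0$, we get $\langle u_\epsilon\rangle\ge-C\epsilon\ln^2\epsilon$ at $s=T_0\epsilon$.

*The action.* Since $\tilde\chi$ is even,
$$\langle1/\eta\rangle\le\frac{1+C\epsilon/s}{\lambda\eta_*},\qquad\langle\eta'^2/4\rangle\le\lambda^2q^2+C\epsilon/s.$$
Expanding $\xi'^2$ and using Theorem 2.1(a), we obtain
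$$\int\Big\langle\frac{\xi'^2}{4\eta}+\frac{\eta'^2}4\Big\rangle\le\lambda^2+\sqrt\lambda\int p\,(g'+\langle a\rangle\ell')+C\int\frac{g'^2+\ell'^2}s+C\epsilon\ln^2\epsilon .$$
All integrals here are over $[T_0\epsilon,1]$. For $\beta<0$, the two branches of $g$ meet at $s=|\beta|^{3/2}\epsilon$. The second branch of $\ell$ is used only for $1-s=O(\epsilon^{1/3})$. Hence
$$\int\frac{g'^2+\ell'^2}s\le C\epsilon\big(|\ln\epsilon|+|\beta|^{3/2}\big)=o\big((1+|\beta|)\epsilon^{2/3}\big).$$
Integration by parts gives
$$\int pg'\le-p_1(1+\kappa)\beta\epsilon^{2/3}+C\epsilon,\qquad\int p\ell'\le\epsilon^{2/3}\int_0^1|p'|\,l+C\epsilon.$$

*The other terms.* We have $\int\epsilon^2\langle\eta\rangle/\ell^2\le\lambda\epsilon^{2/3}\int_0^1\eta_*/l^2+C\epsilon|\ln\epsilon|$. The remaining terms of Lemma 2.4, including that of $\rho$, contribute $O(\epsilon|\ln\epsilon|)$.

At $s=1$ we thus have $\langle u_\epsilon\rangle\ge1-\lambda^2-O(\epsilon^{2/3})$ in case (i). In case (ii), (4.3) gives
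$$\langle u_\epsilon\rangle\ge\big(p_1(1+\kappa)\beta-A-\gamma-o(1+|\beta|)\big)\epsilon^{2/3}.$$
At time $T$ the paths lie in the window defining $M_T$, and their density in $(x,\theta)$ is at most $C/T$. Jensen's inequality gives $M_T\ge c\,e^{\langle u_\epsilon\rangle/\epsilon}$. Since $A=p_1(1+\kappa)\beta^*$ and $\gamma$ is arbitrary, Theorem 4.2 follows. ∎

## 5 Asymptotic behavior of the front

*Proof of Theorems 1.1 and 1.2.* Define
$$X_+(t)=\sup\{x:\rho(t,x)>1/t\},\qquad X_-(t)=\inf\{x\ge\delta_0t^{3/2}:\rho(t,x)<9/10\}.$$

**Step 1 (Leading order).** Let $\bar\alpha=\max(\alpha^*,\limsup X_+(t)/t^{3/2})$. Lemma 2.5 gives $\bar\alpha\le4/3$. By Theorem 2.1(c),
$$\alpha^{*2}/\bar\alpha\ge\tfrac43(1.03)^{-3/2}>1.27.$$
Take $\alpha\in(\bar\alpha,1.34)$ and $\alpha'\in(5/4,\alpha^{*2}/\alpha)$. Consider a point with $1.245\,t^{3/2}\le x\le\alpha't^{3/2}$, and define $T$ by $x=\alpha T^{3/2}$. Then
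$$(\alpha/\alpha^*)^{4/3}<(\alpha/\alpha')^{2/3}\le t/T\le1.1.$$
By (2.6), sequences on the segment from $(T,x)$ to $(t,x)$ are regular. Theorem 4.2(i) allows us to apply Lemma 3.2(a) with $h_T=((\alpha/\alpha^*)^{4/3}-1+o(1))T$ and $r=1$. The local mass at $(t,x)$ is therefore bounded from below, uniformly.

Theorem 3.1(ii) and then Theorem 3.3 show that
$$\rho\to1\ \text{ uniformly on }\ \delta t^{3/2}\le x\le\alpha't^{3/2},\qquad\text{for all }\delta>0,\ \alpha'<\alpha^{*2}/\bar\alpha.\tag{5.1}$$

Now apply Theorem 4.1 with $d=(\alpha^*-\alpha')s^{3/2}$. Here and below, the ranges $\xi\ge2$ and $\eta\ge4$ are covered by Lemma 2.5 and (2.3). Since $\int s^{3/2}|p'|\le\kappa p_1$, we obtain
$$\bar\alpha-\alpha^*\le\kappa\Big(\alpha^*-\frac{\alpha^{*2}}{\bar\alpha}\Big)\le\kappa(\bar\alpha-\alpha^*).$$
Thus $\bar\alpha=\alpha^*$. With (5.1), this gives $X_\pm(t)/t^{3/2}\to\alpha^*$, and $X_-\le X_+$ for large $t$.

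**Step 2 (Concentration).** Let $\alpha'\uparrow\alpha^*$ in the same application of Theorem 4.1. We find that
$$u_\epsilon(1,\xi,\eta)\le-\nu(\eta-\eta_1)^2+o(1)\quad\text{as }\epsilon\to0,\ \xi\to\alpha^*,\tag{5.2}$$
uniformly for $\eta\le4$.

**Step 3 (Upper bound on the front).** Put $Y(t)=\alpha^*t^{3/2}-\beta^*t^{5/6}$. For a fixed large $T_0$, define
$$\Delta(t)=t^{-5/6}\max\big(X_+(t)-Y(t),\ Y(t)-X_-(t)\big)\ge0,\qquad D=D(T)=\sup_{[T_0,T]}\Delta.$$
Step 1 gives $D=o(T^{2/3})$. Theorem 4.1 applies with $d=(\beta^*+D)\epsilon^{2/3}s^{5/6}$. By (1.6), it reads
$$\ln n(T,x,\theta)\le-p_1\frac{x-Y(T)}{\sqrt T}+\big(p_1\kappa D+o(1)\big)T^{1/3}.$$
Integrating in $\theta$, we get
$$X_+(T)\le Y(T)+(\kappa D+o(1))T^{5/6}.\tag{5.3}$$

**Step 4 (Lower bound on the front).** Fix $\gamma\in(0,1)$ and $\delta>0$. We claim that
$$\rho(T,x_T)\to1\quad\text{whenever}\quad\delta T^{3/2}\le x_T\le Y(T)-\big(\kappa D+\gamma(1+D)\big)T^{5/6}.\tag{5.4}$$
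By (5.1), we may assume $x_T/T^{3/2}\to\alpha^*$. By Theorem 3.1(ii), it suffices to bound the local mass from below at all points
$$t=T-O(1),\qquad t\le T,\qquad x=x_T+O(\sqrt T),$$
with constants $L,m$ depending only on $\gamma$.

Let $v=2\eta_1p_1$ and $r=1-v^2/(4\eta_1)$. By (2.1),
$$r=p_1\big(\tfrac32\alpha^*-v\big)>0.$$
Follow backward the line of speed $v\sqrt T$ through $(t,x)$. The curve $\tilde Y(t')=Y(t')+Dt'^{5/6}$ has speed $(\frac32\alpha^*+o(1))\sqrt T$ for $t'=T-o(T)$. The line therefore meets it at a time $t_0=T-o(T)$, with
$$r(t-t_0)=(1+o(1))\,p_1\frac{\tilde Y(t)-x}{\sqrt T}\ge(1-o(1))\,p_1\big((1+\kappa)D+\gamma(1+D)\big)T^{1/3}.$$
Apply Theorem 4.2(ii) at time $t_0$, with $\beta=\beta^*-D$. The mass at the meeting point is at least $e^{-h_T}$, where
$$h_T=\big(p_1(1+\kappa)D+o(1+D)\big)T^{1/3}=o(T).$$
Since $\kappa<1$,
$$(1-\gamma/4)\big((1+\kappa)D+\gamma(1+D)\big)\ge(1+\kappa)D+\tfrac\gamma4(1+D).$$
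Hence $(1-\gamma/4)\,r(t-t_0)\ge h_T+1$ for $T$ large. The hypotheses of Lemma 3.2(b) hold by (2.6), (5.2) and (2.3). That lemma gives the required mass bound, and (5.4) follows.

**Step 5 (Contraction).** By (5.3) and (5.4),
$$\Delta(T)\le\kappa D(T)+o(1+D(T)).$$
Suppose that $D(T)\to\infty$. Then there are $\kappa'<1$ and $T_1$ such that $\Delta\le\kappa'D$ on $[T_1,\infty)$. Taking the supremum gives $D(T)\le\max(D(T_1),\kappa'D(T))$, a contradiction.

So $D$ is bounded, and $\limsup\Delta\le\kappa\sup_{[T_0,\infty)}\Delta$. Letting $T_0\to\infty$ gives $\limsup\Delta\le\kappa\limsup\Delta$. Thus $\Delta\to0$.

This proves the first limit in Theorem 1.1. The second follows from (5.4), with $T_0$ large and $\gamma$ small.

The convergence in Theorem 1.2 follows from Theorem 1.1, (5.2) and (2.3). Finally, (2.1) gives $\frac32\alpha^*=1/p_1+\eta_1p_1>2\sqrt{\eta_1}$, because $\eta_1p_1^2\ne1$. ∎

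## Appendix A. Proof of Theorem 2.1

### A.1 The minimizer

The path $\xi=\frac43s^{3/2}$, $\eta=s(2-s)$ has action $\ln2+\frac13<1.03$. By scaling, $(4/(3\alpha^*))^{4/3}\le1.03$.

The action is convex, lower semicontinuous and coercive in $H^1$, so a minimizer exists. Its second component is unique, by strict convexity of $\int\eta'^2$. Replacing $\eta$ by $\int_0^s|\eta'|$ does not increase the action, so $\eta_*$ is nondecreasing. The constraint then forces $\eta_*>0$ on $(0,1]$, and $\xi_*$ is unique as well.

Variations of $\eta$ give $\eta_*''=-2p^2$ and $\eta_*'(1)=0$. So $\eta_*'=2q$, and $\eta_*$ is concave.

Nonnegative variations of $\xi$ show that $p$ is nonincreasing. Variations of both signs show that $p$ is locally constant outside the contact set
$$\mathcal K=\{s\in(0,1):\xi_*(s)=\alpha^*s^{3/2}\}.$$
They also show that $p$ vanishes near $1$ if $\xi_*(1)>\alpha^*$. The function $p$ is not constant, since otherwise $\xi_*=O(s^2)$, against the constraint. In particular $\mathcal K\neq\emptyset$.

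At $s\in\mathcal K$, the constraint gives $\xi_*'(s-)\le\frac32\alpha^*\sqrt s\le\xi_*'(s+)$. Since $p$ is nonincreasing, these are equalities. Hence $p$ is continuous, and
$$p=\hat p:=\frac{3\alpha^*\sqrt s}{4\eta_*}\quad\text{on }\mathcal K.$$
Because $\eta_*'(1)=0$, the function $\hat p$ is strictly increasing near $1$. So $\mathcal K$ has a largest element $\tau<1$. Then $p=\hat p(\tau)>0$ on $[\tau,1]$, which implies $\xi_*(1)=\alpha^*$.

By concavity of $\eta_*$, the function $\sqrt s\,\hat p$ is nondecreasing. Let $s<s'$, and let $\sigma\le\sigma'$ be the first and last points of $\mathcal K\cap[s,s']$. Then
$$1\le\frac{p(s)}{p(s')}=\frac{\hat p(\sigma)}{\hat p(\sigma')}\le\sqrt{s'/s}.$$
If there are no such points, the ratio is $1$. Thus $p$ is locally Lipschitz and $\sqrt s\,p$ is nondecreasing. The bounds in (a) follow by integration. This proves (a) and (b).

### A.2 Identities, and the bound $\kappa<1$

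The variation $\eta\mapsto\lambda\eta$ gives $\int\eta_*p^2=2\int q^2$. Since the action is $1$, we get $\int p\,\xi_*'=4/3$. As $p$ is nonincreasing and nonconstant, $\alpha^*p_1<4/3$.

The energy $\mathsf e=\eta_*p^2+q^2$ satisfies $\mathsf e'=\xi_*'p'$. Hence $s\,\mathsf e'=\frac32\xi_*p'$ almost everywhere, and
$$1=\int_0^1\mathsf e=\eta_1p_1^2-\frac32\int_0^1\xi_*p'=\eta_1p_1^2-\frac32\Big(\alpha^*p_1-\frac43\Big).$$
This proves (2.1).

Put $r=\sqrt\tau$. On $[\tau,1]$ we have $\xi_*'=\frac32\alpha^*r+2p_1^3\big((1-\tau)^2-(1-s)^2\big)$. The integral of $\xi_*'$ over this interval is $\alpha^*(1-r^3)$. Therefore
$$\frac{2+r}{(1-r)(1+r)^3}=\frac{8p_1^3}{3\alpha^*}<2\Big(\frac4{3\alpha^*}\Big)^4\le2(1.03)^3<2.19.$$
The left side is increasing for $r\ge1/2$, and it exceeds $2.24$ at $r=0.78$. Hence $r<0.78$.

On $(0,\tau)$ we have $|p'|\le p_1r/(2s^{3/2})$. It follows that $\kappa\le\frac32r^{5/3}$. Since $0.78^5<0.289<(2/3)^3$, we conclude that $\kappa<1$. This proves (c).

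### A.3 Comparison of $\Phi_0$ and $\Phi_1$

Define
$$\mathcal N=p\,\xi_*+q\,\eta_*-sq^2-\int_0^s\mathsf e,\qquad f=\eta_*-2sq=\int_0^s2\sigma p^2\,d\sigma .$$
Then $\mathcal N(0+)=0$ and $0\le f\le2s^2p^2\le Cs$. A direct computation gives
$$\Phi_0-\Phi_1=\mathcal N-p\,\xi+\frac{(\eta-\eta_*+f)^2}{4s}-\frac\nu s(\eta-\eta_*)^2\ \ge\ \mathcal N-p\,\xi-\frac{2\nu f^2}s$$
for $\nu\le1/8$. Moreover $\mathcal N'=p'\xi_*+2sqp^2$.

Almost everywhere on $\mathcal K$, we have $p'=\hat p'=p\big(\frac1{2s}-\frac{2q}{\eta_*}\big)$ and $\xi_*=\frac43s\eta_*p$. There,
$$\mathcal N'=\tfrac23p^2(\eta_*-sq)\ge\tfrac13\eta_*p^2.$$
On $(0,\tau)\setminus\mathcal K$, we have $\mathcal N'=2sqp^2\ge c\,\eta_*p^2$, because $f\le Cs$ and $q\ge q(\tau)>0$.

Since $\eta_*p^2=p\,\xi_*'/2$ and $p$ is nonincreasing, integration gives $\mathcal N\ge c\,p\,s^{3/2}$ on $(0,\tau]$. Also $f^2/s\le4p^4s^3\le Cp\,s^{3/2}$. For $s\le\tau$ and $\xi\le\delta_0s^{3/2}$, we obtain
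$$\Phi_0-\Phi_1\ge(c-\delta_0-C\nu)\,p\,s^{3/2}.$$
Taking $\delta_0$ and $\nu$ small and using $p\ge p_1$ proves (d). ∎

## References

[1] G. Barles, S. Mirrahimi, B. Perthame, Concentration in Lotka-Volterra parabolic or integral equations: a general convergence result, *Methods Appl. Anal.* 16 (2009).

[2] O. Bénichou, V. Calvez, N. Meunier, R. Voituriez, Front acceleration by dynamic selection in Fisher population waves, *Phys. Rev. E* 86 (2012).

[3] N. Berestycki, C. Mouhot, G. Raoul, Existence of self-accelerating fronts for a non-local reaction-diffusion equations, arXiv:1512.00903.

[4] E. Bouin, V. Calvez, N. Meunier, S. Mirrahimi, B. Perthame, G. Raoul, R. Voituriez, Invasion fronts with variable motility: phenotype selection, spatial sorting and wave acceleration, *C. R. Math.* 350 (2012).

[5] E. Bouin, C. Henderson, L. Ryzhik, Super-linear spreading in local and non-local cane toads equations, *J. Math. Pures Appl.* 108 (2017).

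[6] E. Bouin, C. Henderson, L. Ryzhik, The Bramson logarithmic delay in the cane toads equations, *Quart. Appl. Math.* 75 (2017).

[7] M. Bramson, Convergence of solutions of the Kolmogorov equation to travelling waves, *Mem. Amer. Math. Soc.* 44 (1983).

[8] V. Calvez, C. Henderson, S. Mirrahimi, O. Turanova, T. Dumont, Non-local competition slows down front acceleration during dispersal evolution, *Ann. H. Lebesgue* 5 (2022), 1–71.

[9] V. Calvez, K.-Y. Lam, Uniqueness of the viscosity solution of a constrained Hamilton-Jacobi equation, *Calc. Var. Partial Differential Equations* 59 (2020).

[10] E. B. Davies, Explicit constants for Gaussian upper bounds on heat kernels, *Amer. J. Math.* 109 (1987).

[11] O. Diekmann, P.-E. Jabin, S. Mischler, B. Perthame, The dynamics of adaptation: an illuminating example and a Hamilton-Jacobi approach, *Theor. Popul. Biol.* 67 (2005).

[12] L. C. Evans, P. E. Souganidis, A PDE approach to geometric optics for certain semilinear parabolic equations, *Indiana Univ. Math. J.* 38 (1989).

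[13] M. Fang, O. Zeitouni, Slowdown for time inhomogeneous branching Brownian motion, *J. Stat. Phys.* 149 (2012).

[14] R. S. Hamilton, A matrix Harnack estimate for the heat equation, *Comm. Anal. Geom.* 1 (1993).

[15] P.-E. Jabin, G. Raoul, On selection dynamics for competitive interactions, *J. Math. Biol.* 63 (2011).

[16] P. Maillard, O. Zeitouni, Slowdown in branching Brownian motion with inhomogeneous variance, *Ann. Inst. H. Poincaré Probab. Statist.* 52 (2016).

[17] J. Moser, A Harnack inequality for parabolic differential equations, *Comm. Pure Appl. Math.* 17 (1964).

[18] J. Nash, Continuity of solutions of parabolic and elliptic equations, *Amer. J. Math.* 80 (1958).

[19] J. Nolen, J.-M. Roquejoffre, L. Ryzhik, Power-like delay in time inhomogeneous Fisher-KPP equations, *Comm. Partial Differential Equations* 40 (2015).
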